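\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\fq}{\mathbb F_q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\KK}{\mathbb K}
\newcommand{\HH}{\mathcal H_{2g+1}}
\newcommand{\bH}{\mathbf H}
\newcommand{\TT}{\mathcal T}
\newcommand{\Kos}{\mathcal K}
\newcommand{\CC}{\mathcal C}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\USp}{\operatorname{USp}}
\newcommand{\ave}[1]{\left\langle#1\right\rangle}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}

\begin{document}

\title[High powers in arbitrary families]
{Traces of high powers of the Frobenius class in arbitrary families of hyperelliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

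\begin{abstract}
Let $\Theta\in\USp(2g)$ be the Frobenius class of a hyperelliptic curve of genus $g$ over $\fq$. For fixed $q$ and large $g$, the mean of $\tr\Theta^n$ has so far been computed only in highly structured ensembles. We show that for high powers only the size of the ensemble matters. In characteristic at least $5$ and for $q$ large in terms of $A$, the traces with $3g<n<Ag$ (apart from the very beginning of this range) cancel in every family which is defined by $O(g)$ equations of bounded degree and has dimension at least $(1+\epsilon)g$. No smoothness, genericity or monodromy hypothesis is made, and the threshold for the dimension is sharp. We deduce the Katz--Sarnak one-level density, with its lower order term and arbitrarily large support, for curves whose coefficients, other than the last $\epsilon g$, satisfy any soluble system of a small multiple of $g$ equations of bounded degree. The proof compares the $p$-adic and complex sizes of Frobenius eigenvalues.
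\end{abstract}

\maketitle

\section{Introduction}

Let $\fq$ be a finite field of characteristic $p\geq5$, and let $g\geq 2$. The hyperelliptic ensemble $\HH$ consists of the square-free polynomials
$$Q(x)=x^{2g+1}+Q_{2g}x^{2g}+\dots+Q_0\in\fq[x]\;.$$
Each of them defines a curve $y^2=Q(x)$ of genus $g$. By Weil's theorem its zeta function is
$$\frac{\det(I-u\sqrt q\,\Theta_Q)}{(1-u)(1-qu)}$$
for a conjugacy class $\Theta_Q$ in $\USp(2g)$, the Frobenius class.

When $q\to\infty$, Deligne's equidistribution theorem \cite{Deligne} describes how $\Theta_Q$ varies in any algebraic family. Katz and Sarnak \cite{KS,KS-BAMS} predicted that random matrix statistics also govern the limit where $q$ is fixed and $g\to\infty$. The first test of this is the mean of $\tr\Theta_Q^n$, which should be compared with
\begin{equation}\label{RMT}
\int_{\USp(2g)}\tr U^n\,dU=
\begin{cases}-1,& 0<n\leq 2g,\ n\text{ even},\\ 0,&\text{all other } n>0.\end{cases}
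\end{equation}
Rudnick \cite{Rudnick} carried out this comparison over $\HH$ for $n$ nearly as large as $4g$, and asked for larger $n$. His analytic method has been developed in \cite{ERR,BF,Chinis,BCDGL}. For $q$ large, the barrier $4g$ was passed by Wang \cite{Wang}, using the homological stability theorems of Bergstr\"om, Diaconu, Petersen and Westerland \cite{BDPW} and of Miller, Patzt, Petersen and Randal-Williams \cite{MPPRW}. See \cite{ES,Ma} for related vanishing theorems.

Both approaches depend on the shape of the ensemble. The first needs a duality for character sums over all polynomials of a given degree, and the second needs a sequence of spaces with stable homology, such as configuration spaces. Neither is available once general polynomial equations are imposed on $Q$. Our aim is a result for fixed $q$ which, like Deligne's, applies to an arbitrary family.

Let $\bH\subset\A^{2g+1}$ be the variety of monic square-free polynomials of degree $2g+1$, so that $\bH(\fq)=\HH$. By a \emph{family of complexity at most $D$} we mean a Zariski closed set
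$$Y\subset \bH\times\A^N,\qquad 0\leq N\leq Dg,$$
whose projection to $\bH$ has finite fibres, and which is defined over $\fq$ by at most $Dg$ equations of degree at most $D$ in the $Q_i$ and the $N$ extra variables. For instance one may prescribe any set of coefficients, or impose any quadratic relations on them, or consider factorizations $Q=F(F+1)G$. The set $Y$ may be singular or reducible. We write $\Theta_y$ for the Frobenius class attached to $y\in Y(\fq)$, and $\ave{\,\cdot\,}_Y$ for the average over $Y(\fq)$. Throughout, $C$ denotes a constant depending only on $D$, not always the same one.

Our main result is:

\begin{thm}\label{main}
Let $Y$ be a family of complexity at most $D$ and of dimension $s$, and put $n_p=(2+\frac2{p-3})g$. Then for all $n>2g$,
$$\Big|\sum_{y\in Y(\fq)}\tr\Theta_y^n\Big|\leq C^n q^{s-\kappa/2},\qquad
\kappa=\min\Big(s-g-1,\ \frac{p-3}{p-1}(n-n_p)\Big).$$
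In particular, for $n\geq5g$ the sum is at most $C^nq^{(s+g+1)/2}$.
\end{thm}

Note that $n_p\leq 3g$, and that $n_p$ approaches the transition point $2g$ of \eqref{RMT} as $p$ grows. Taking $q^{\epsilon/12}\geq C^A$ we get

\begin{cor}\label{cor high}
Let $A,D,\epsilon>0$ and let $q$ be sufficiently large in terms of these. If $Y$ has complexity at most $D$, dimension $s\geq(1+\epsilon)g$ and at least $q^{s-\epsilon g/12}$ rational points, then for $n_p+\epsilon g\leq n\leq Ag$,
$$\ave{\tr\Theta^n}_Y=\int_{\USp(2g)}\tr U^n\,dU+O_q(q^{-\epsilon g/12})\;.$$
\end{cor}

Thus every family with a little more than half the dimension of $\bH$ obeys the random matrix prediction for high powers. The threshold cannot be lowered: in \S\,\ref{sec:sharp} we give families of dimension $g+1$ with no cancellation.

Small powers do depend on the family, since equations such as $Q(0)=1$ bias the number of points. We can treat all powers at once if a few of the coefficients are left free.

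\begin{thm}\label{all powers}
Let $1\leq b\leq 2g+1$. Let $Y\subset\bH$ be defined by at most $Dg$ equations of degree at most $D$ which do not involve $Q_0,\dots,Q_{b-1}$, and let $\rho$ be the proportion of all monic polynomials of degree $2g+1$ which satisfy them. Then for all $n\geq0$,
$$\Big|\sum_{Q\in Y(\fq)}\tr\Theta_Q^n-\rho\sum_{Q\in\HH}\tr\Theta_Q^n\Big|\leq C^{g+n}q^{2g+2-b/144}\;.$$
\end{thm}

The proofs use no information about the topology of $Y$. The sums are governed by Frobenius eigenvalues $\beta$ on cohomology with coefficients in a high symmetric power. An infinitesimal calculation shows that in low degrees every such $\beta$ has small $p$-adic valuation. The same then holds for $\bar\beta$, whereas $\beta\bar\beta$ is a high power of $q$. So these degrees contribute nothing.

This is a $p$-adic form of the argument behind Nori's connectivity theorem \cite{Nori}, where exactness of Koszul complexes (as in Green \cite{Green}) is played against Hodge symmetry; see also \cite{Fakhruddin} for abelian varieties. The valuations are bounded with the operator of Dwork and Monsky \cite{Monsky}, composed with a differential operator as in Coleman's work on modular curves \cite{Coleman}.

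We do not prove the Katz--Sarnak conjecture in full. As in \cite{Wang}, $q$ must grow with $A$. For the full ensemble our range $n\ll g\log q$ is in fact shorter than the one provided by homological stability. Characteristic $3$ is excluded because of a loss of $a!$ in Lemma~\ref{homotopy}.

\subsection{Application: The one-level density}

Let $f$ be an even Schwartz function. For $U\in\USp(2g)$ with eigenvalues $e^{i\theta_1},\dots,e^{i\theta_{2g}}$, the low-lying eigenphases are counted by
\begin{equation}\label{Zf}
Z_f(U)=\sum_{i=1}^{2g}\sum_{k\in\Z}f\Big(2g\Big(\frac{\theta_i}{2\pi}-k\Big)\Big)
=\widehat f(0)+\frac1g\sum_{n\geq1}\widehat f\Big(\frac n{2g}\Big)\tr U^n\;.
\end{equation}

\begin{cor}\label{cor density}
Let $A,D>0$ and $0<\epsilon\leq1$, and fix $q$ sufficiently large in terms of these. For each $g$ take any system of equations of degree at most $D$ in the coefficients $Q_i$, $i\geq\epsilon g$, which is soluble over $\fq$ and whose degrees add up to at most $\epsilon g/500$. Let $Y\subset\bH$ be the family it defines. If $\widehat f$ is supported in $(-A,A)$, then as $g\to\infty$
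$$\ave{Z_f}_Y=\int_{\USp(2g)}Z_f(U)\,dU+\frac1g\Big(\widehat f(0)\sum_{P}\frac{\deg P}{|P|^2-1}-\frac{\widehat f(1)}{q-1}\Big)+o\Big(\frac1g\Big),$$
uniformly in the system. Here $P$ runs over the monic irreducible polynomials, and $|P|=q^{\deg P}$.
\end{cor}

When there are no equations, this is \cite[Corollary 3]{Rudnick} for $A=2$, and the leading term for general $A$ is due to Wang \cite{Wang}.

To deduce the corollary, first take $Y=\bH$. Write $\widehat f=\widehat f_1+\widehat f_2$ with $\widehat f_1$ supported in $(-2,2)$ and $\widehat f_2$ vanishing on $[-\frac74,\frac74]$. Rudnick's result applies to $f_1$. By \eqref{Zf} and Corollary~\ref{cor high}, $f_2$ contributes an exponentially small amount. For general $Y$, Warning's second theorem \cite[Theorem 6.11]{LN} gives $\rho\geq q^{-\epsilon g/500}$. Theorem~\ref{all powers}, used also with $n=0$ to count $Y(\fq)$, then shows that
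$$\ave{\tr\Theta^n}_Y=\ave{\tr\Theta^n}_{\bH}+O_q(gq^{-\epsilon g/500}),\qquad n\leq 2Ag,$$
provided that $q^{\epsilon/500}\geq C^{1+2A}$. Now use \eqref{Zf} again.

\section{Quadratic L-functions and their averages}

\subsection{}
We refer to \cite{Rosen} for the following facts. Sums over polynomials are over monic ones unless we say otherwise. For any monic $Q$ of degree $2g+1$ put $\chi_Q(f)=\leg Qf$ and
\begin{equation}\label{def eh}
\begin{split}
e_j(Q)&=(-1)^jq^{-j/2}\sum_{\deg f=j}\chi_Q(f),\\
h_a(Q)&=q^{-a/2}\sum_{\deg f=a}\mu(f)\chi_Q(f)\;.
\end{split}
\end{equation}
The L-function $\sum_f\chi_Q(f)u^{\deg f}$ is a polynomial of degree at most $2g$, whose inverse roots have modulus $\sqrt q$ or $1$. Thus $e_j$ and $h_a$ are the elementary and complete symmetric functions of $2g$ numbers in the closed unit disc, and
\begin{equation}\label{trivial}
|h_a(Q)e_j(Q)|\leq2^{4g+a}\;.
\end{equation}
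When $Q$ is square-free, these numbers are the eigenvalues of $\Theta_Q$. In that case $e_j=e_{2g-j}$, and logarithmic differentiation gives
\begin{equation}\label{Newton}
\tr\Theta_Q^n=\sum_{j=1}^{\min(n,2g)}(-1)^{j-1}j\,h_{n-j}(Q)e_j(Q),\qquad n\geq1\;.
\end{equation}

\subsection{}\label{sec:roots}
From now on $a\geq0$ and $0\leq j\leq2g$ are given, and $w=a+j$. Let $Y$ be a variety over $\fq$ with a map $y\mapsto Q_y$ to $\bH$. Consider the integers
$$S_\nu(Y)=q^{\nu w/2}\sum_{y\in Y(\mathbb F_{q^\nu})}h_a(Q_y)e_j(Q_y),\qquad \nu\geq 1,$$
where $h_a$ and $e_j$ are formed over $\mathbb F_{q^\nu}$. They are the sums of the traces of Frobenius on the sheaf $\Sym^aH^1\otimes\bigwedge^jH^1$, which is pure of weight $w$. By the Grothendieck trace formula there is a unique expression
\begin{equation}\label{roots}
S_\nu(Y)=\sum_\gamma m_\gamma\gamma^\nu
\end{equation}
with finitely many distinct $\gamma\in\mathbb C^\times$ and nonzero integers $m_\gamma$. We call these $\gamma$ the \emph{roots} of $Y$. Since $S_\nu$ is real, the set of roots is stable under complex conjugation. By Deligne \cite[3.3.4]{Deligne}, $\gamma\bar\gamma=q^i$ for an integer $i\leq 2\dim Y+w$, the \emph{weight} of $\gamma$.

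\subsection{}
We first bound the number of roots. This is the only place where the complexity enters.

\begin{lem}\label{count}
If $Y$ has complexity at most $D$ then $\sum_\gamma|m_\gamma|\leq C^{g+a}$.
\end{lem}

\begin{proof}
Let $\mathbf e$ be a nontrivial additive character of $\fq$, extended to $\mathbb F_{q^\nu}$ by the trace. Let $\chi$ be the quadratic character of $\mathbb F_{q^\nu}$ and $\mathfrak g_\nu$ its Gauss sum, so that $-\mathfrak g_\nu=(-\mathfrak g_1)^\nu$. Suppose that $f$ is monic of degree $r\geq 1$ and that $G$ is coprime to $f$. Let $\ell(v)$ be the coefficient of $x^{r-1}$ in the remainder of $v$ modulo $f$. The quadratic form $v\mapsto\ell(Gv^2)$ on residues modulo $f$ has determinant
$$\Delta=(-1)^{r(r-1)/2}\prod_{f(\alpha)=0}G(\alpha),$$
and hence $\sum_{v\bmod f}\mathbf e(\ell(Gv^2))=\mathfrak g_\nu^r\chi(\Delta)$.

For $G=Q$ this equals $(\pm1)^\nu(-\mathfrak g_\nu)^r\cdot(-1)^r\chi_Q(f)$, with a sign depending only on $r$ and $q$. For $G=f'Q$ it equals $(-\mathfrak g_\nu)^r\mu(f)\chi_Q(f)$, by Pellet's formula $\chi(\operatorname{disc}f)=(-1)^r\mu(f)$. In both cases the corresponding term of \eqref{def eh} vanishes when $G$ is not coprime to $f$.

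Coprimality and the remainder $v_1$ of $Gv^2$ are expressed by
$$Gu=1+fu_1,\qquad Gv^2=v_1+fv_2,\qquad \deg u,\deg v,\deg v_1<r,$$
and these equations determine $u,u_1,v_1,v_2$ uniquely. The coprimality of $Q'$ and $Q$ is expressed in the same way. It follows that for some $\alpha\neq0$ independent of $\nu$, the number $\alpha^\nu S_\nu(Y)$ is the sum of $\mathbf e(\text{a linear form})$ over the $\mathbb F_{q^\nu}$-points of an affine variety defined by $O_D(g+a)$ equations of degree at most $\max(D,4)$ in $O_D(g+a)$ variables.

By Bombieri \cite{Bombieri}, or Katz \cite[Theorem 12]{Katz}, the L-function of such a sum with $r_1$ equations of degree at most $d$ in $r_2$ variables has at most $(C_0d)^{r_1+r_2}$ zeros and poles, where $C_0$ is absolute.
\end{proof}

\section{A Koszul complex}

In this section $\KK$ is an algebraically closed field of characteristic $p$.

\subsection{The Kodaira--Spencer map}
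Let $E$ be the space of polynomials of degree $<g$ over $\KK$. We identify it with the regular differentials on $y^2=Q(x)$ by $P\mapsto P\,dx/y$. The cup product identifies $H^1_{dR}/E$ with $E^*$. The Gauss--Manin connection in a tangent direction $\dot Q$ to $\bH$ induces a linear map $E\to E^*$, the Kodaira--Spencer class of $\dot Q$.

Let $\TT$ be the dual of the space of polynomials of degree $\leq2g-2$. We regard $t\in\TT$ as the map $E\to E^*$ given by the bilinear form $t(P_1P_2)$.

\begin{lem}\label{KS}
At every $Q\in\bH(\KK)$ the Kodaira--Spencer classes form the space $\TT$.
\end{lem}

\begin{proof}
The derivative of $P_1\,dx/y$ in the direction $\dot Q$, where $\deg\dot Q\leq 2g$, is $-P_1\dot Q\,dx/2y^3$. Its only poles are double poles at the points $(\xi,0)$ with $Q(\xi)=0$. There $y$ is a local parameter and $dx=2y\,dy/Q'(x)$. The residue formula for the cup product with $P_2\,dx/y$ therefore gives
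$$\pm2\sum_{Q(\xi)=0}\frac{\dot Q(\xi)}{Q'(\xi)^2}P_1(\xi)P_2(\xi)\;.$$
(This is an identity of regular functions over $\Z[\frac12]$, so it suffices to check it over $\mathbb C$.) The $2g+1$ values $\dot Q(\xi)$ are arbitrary, and the evaluations at the points $\xi$ span $\TT$.
\end{proof}

\subsection{Two lemmas on complexes}
Suppose that a vector space $T$, with basis $t_i$, acts on $N$ by commuting operators. The Koszul complex is $\Kos(T,N)=\bigwedge^\bullet T^*\otimes N$ with differential $\sum_i t_i^*\wedge t_i$, and its cohomology is written $H^k(T,N)$. Our modules will carry a grading, called the \emph{level}, which $T$ lowers by one. We give $\bigwedge T^*$ level zero, so that $H^k(T,N)$ is graded by level. For $N$ of finite dimension, let $\lambda_k(T,N)$ be the largest level occurring in $H^i(T,N)$ for some $i\leq k$.

\begin{lem}\label{subspace}
If $T'\subset T$ has codimension at most $c$ then
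$$\lambda_k(T,N)\leq\lambda_k(T',N)\leq\lambda_{k+c}(T,N)\;.$$
\end{lem}

\begin{proof}
By induction we may assume $T=T'\oplus\KK t$. Omitting $N$ from the notation, we have an exact sequence
$$H^{i-1}(T')\to H^i(T)\to H^i(T')\xrightarrow{\ t\ }H^i(T')\to H^{i+1}(T)$$
in which the unlabelled maps preserve the level. The first three terms give the first inequality. A nonzero class of top level in $H^i(T')$ is not in the image of $t$, so it survives in $H^{i+1}(T)$. This gives the second.
\end{proof}

The next statement is a form of the acyclicity lemma of Peskine and Szpiro.

\begin{lem}\label{acyclicity}
Let $0\to L^0\to L^1\to\cdots$ be a complex of finite free modules over a polynomial ring over $\KK$. If its fibre at every prime ideal of height $\leq k$ is exact in degrees $\leq k$, then the complex itself is exact in degrees $\leq k$.
\end{lem}

\begin{proof}
Otherwise let $i\leq k$ be minimal with $H^i\neq0$, and let $\mathfrak p$ be an associated prime of $H^i$. The cokernel of $L^{i-1}\to L^i$ has a free resolution of length $i$. It contains $H^i$, so it has depth zero at $\mathfrak p$. By the Auslander--Buchsbaum formula $\mathfrak p$ has height at most $i$. The fibre at $\mathfrak p$ is then exact in degree $i$, whence $H^i_{\mathfrak p}=0$, a contradiction.
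\end{proof}

\subsection{Exactness}
Let $u_1,\dots,u_g$ be a basis of $E$. Let $\Gamma E$ be the divided power algebra, with its basis $u^{[\alpha]}$, $\alpha\in\Z_{\geq0}^g$, and let $\partial_i$ be the operator which lowers $\alpha_i$ by one (and gives zero if $\alpha_i=0$). Put
$$N=\textstyle\bigwedge^j(E\oplus E^*),\qquad G=\Gamma E\otimes\Sym E^*\otimes N\;.$$
An element $t\in\TT$ acts on $E\oplus E^*$, killing $E^*$, and hence on $N$ as a derivation. It acts on $G$ by
$$\sum_i\partial_i\otimes t(u_i)\otimes1+1\otimes1\otimes t\;.$$
These operators commute. The level of a monomial is the number of its factors from $E$, with $u^{[\alpha]}$ counted as $\sum\alpha_i$ factors. The Koszul differential preserves the sum of degree and level, and we let $\Kos_m$ be the subcomplex on which this sum is $m$.

\begin{prop}\label{Koszul}
Let $T\to\TT$ be a linear map of finite-dimensional spaces whose cokernel has dimension at most $c$. Let $0\leq k<g-c$ and put
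\begin{equation}\label{omega}
\omega_k=\min(j,\ 2g-j,\ 2k+c+1)\;.
\end{equation}
If $m>k+\frac12(j+\omega_k)$ then $\Kos_m(T,G)$ is exact in degrees $\leq k$.
\end{prop}

\begin{proof}
The complex $\Kos_m(T,G)$ consists of finite free modules over $\Sym E^*$, the ring of functions on $E$. By Lemma~\ref{acyclicity} it suffices to treat its fibre at a prime of height at most $k$. After extending scalars, this is the fibre at a polynomial $P$ which is a generic point of a subvariety of $E$ of codimension at most $k$. It is $\Kos_m(T,\Gamma E\otimes N)$, where $t$ now acts on $\Gamma E$ by $\sum_it(Pu_i)\partial_i$.

We claim that the map $T\to E^*$, $t\mapsto t(P\,\cdot\,)$, is onto. If not, then $PP_1\in T^\perp$ for some nonzero $P_1\in E$, where $T^\perp$ is the annihilator of the image of $T$ and has dimension at most $c$. A nonzero polynomial has only finitely many divisors up to scalars. So the $P$ with this property form a set of dimension at most $c$, that is of codimension at least $g-c>k$. This proves the claim.

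Write $T=T_P\oplus T_1$, where $T_P$ is the kernel and $T_1\cong E^*$. The complex $\Kos(T_1,\Gamma E)$ is the graded dual of the Koszul resolution of $\KK$ over $\Sym E^*$, so its cohomology is $\KK$, in degree and level zero. (This is the reason for using divided powers.) Restriction to $T_P$ and the projection $\Gamma E\to\KK$ give a map of complexes
$$\Kos(T,\Gamma E\otimes N)\to\Kos(T_P,N)$$
which preserves levels. Filter both sides by the level in $N$. On the graded pieces $T$ acts trivially on $N$, and the map is a quasi-isomorphism by what was just said. Hence it is a quasi-isomorphism. An element of $\Kos_m$ of degree $\leq k$ has level at least $m-k$, so it remains to show that
\begin{equation}\label{level bound}
2\lambda_k(T_P,N)-j\leq\omega_k\;.
\end{equation}

All levels in $N$ are at most $\min(j,g)$. This gives the bounds $j$ and $2g-j$ in \eqref{level bound}.

For the third bound put $r=g-1-k$. The polynomials in $E$ with fewer than $r$ distinct roots form a set of dimension at most $r$, that is of codimension greater than $k$. So $P$ has distinct roots $\xi_1,\dots,\xi_r$. Let $\mathcal R\subset\TT$ be spanned by the evaluations $t_1,\dots,t_r$ at these roots. Choose $T'\subset T$ mapping isomorphically onto the intersection of $\mathcal R$ with the image of $T$. Then $T'\subset T_P$, and the image of $T'$ has codimension at most $c$ in $\mathcal R$. By Lemma~\ref{subspace},
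$$\lambda_k(T_P,N)\leq\lambda_k(T',N)\leq\lambda_{k+c}(\mathcal R,N)\;.$$

Take a basis $v_1,\dots,v_g$ of $E$ with $v_i(\xi_l)=\delta_{il}$. Then $t_l$ sends $v_l$ to $v_l^*$ and kills the other $v_i$. We have $\bigwedge(E\oplus E^*)=\bigotimes_{l=1}^gN_l$, where $N_l$ has basis $1,v_l,v_l^*,v_l\wedge v_l^*$. Define the \emph{excess} of a monomial as twice its level minus its exterior degree. For $l\leq r$, the group $H^0(\KK t_l,N_l)$ is spanned by $1,v_l^*,v_l\wedge v_l^*$ and has excess at most $0$. The groups $H^1(\KK t_l,N_l)$ for $l\leq r$, and the spaces $N_l$ for $l>r$, have excess at most $1$. By the K\"unneth formula $H^i(\mathcal R,N)$ has excess at most $i+g-r=i+k+1$. Taking $i\leq k+c$ proves \eqref{level bound}.
\end{proof}

\section{The slopes of Frobenius}\label{sec:slopes}

Call a variety $U$ over $\fq$ with a map to $\bH$ \emph{standard} if it is finite and \'etale over $\A^s$ and the map $U\to\bH$ is injective on tangent spaces. In this section $U$ is standard, $c=2g+1-s$ and $q=p^l$. By Lemma~\ref{KS}, Proposition~\ref{Koszul} applies with this $c$ to the tangent space at every geometric point of $U$.

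\subsection{Rigid cohomology}\label{sec:rigid}
Let $W$ be the ring of Witt vectors of $\fq$ and $K=W[1/p]$. Fix an isomorphism $\overline K\cong\mathbb C$, and normalize the valuation by $v_q(q)=1$. For $\varrho>1$ let $R_\varrho$ be the Banach space of series $\sum c_\alpha z^\alpha$ over $K$ in $z_1,\dots,z_s$ with $|c_\alpha|_p\,\varrho^{|\alpha|}\to0$. Let $R$ be the ring of series with coefficients in $W$ which lie in some $R_\varrho$.

The cover $U\to\A^s$ lifts to a finite \'etale $R$-algebra $S$. It is a free $R$-module, by the Quillen--Suslin theorem and Nakayama's lemma. The Frobenius lift $\sigma$ of $R$ with $\sigma(z_i)=z_i^p$ extends to $S$, and $S$ is free over $\sigma(S)$ on the monomials $z^\alpha$ with $0\leq\alpha_i<p$. The module $\Omega^k$ of $k$-forms is free over $S$ on the $dz_I$, $\#I=k$.

Lift the coefficients of $Q$ to $S$. Let $H$ be the first de Rham cohomology of the resulting smooth projective curve over $S$, with its Gauss--Manin connection $\nabla$. The submodule $F^1H$ of regular differentials is free, and $H/F^1H$ is its dual. The module $H[1/p]$ underlies an overconvergent $F$-isocrystal, the pull-back of the one attached to the universal curve over $\bH$ by \cite[Th\'eor\`eme 5]{Berthelot}. Let $\Phi:\sigma^*H[1/p]\to H[1/p]$ be its Frobenius. The $p$-adic completion of $H$ is the Dieudonn\'e crystal of the Jacobian \cite{BBM}. The Verschiebung $p\Phi^{-1}$ is therefore integral, and its image modulo $p$ is $\sigma^*F^1H$. Thus
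\begin{equation}\label{Verschiebung}
\Phi^{-1}(H)\subset\sigma^*(H+p^{-1}F^1H)\;.
\end{equation}

Put $M=\Sym^aH\otimes\bigwedge^jH$, with the induced filtration, connection and Frobenius. Its de Rham complex is filtered by
$$\CC^k=M\otimes_S\Omega^k,\qquad F^m\CC^k=F^{m-k}M\otimes_S\Omega^k\;.$$
The cohomology $H^k$ of $\CC[1/p]$ is the rigid cohomology of $U$ with coefficients in $M$. The maps $\Phi$ and $\sigma$ induce an endomorphism $\phi$ of $\CC[1/p]$, and $\phi^l$ is $K$-linear. We need three facts.
\begin{itemize}
\item[(R1)] $H^k$ has finite dimension \cite{Kedlaya finite}.
\item[(R2)] Every root of $U$ is of the form $q^{s+w}/\beta$, where $\beta$ is an eigenvalue of $\phi^l$ on some $H^k$.
\item[(R3)] The eigenvalues $\beta$ of $\phi^l$ on $H^k$ satisfy $\beta\bar\beta\geq q^{w+k}$.
\end{itemize}
Here (R2) is the trace formula of \'Etesse and Le Stum, combined with Poincar\'e duality and the isomorphism of isocrystals $M^\vee\cong M(w)$; see \cite[\S2.1]{Kedlaya Weil}. Fact (R3) is Kedlaya's $p$-adic version of Deligne's theorem \cite[Theorem 5.3.2]{Kedlaya Weil}. It applies because $M$ is pure of weight $w$ and its characteristic polynomials at closed points have real coefficients.

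\subsection{The Dwork operator}
Define $\tau$ on $\Omega^\bullet[1/p]$ as follows. For $f\in S$ and $0\leq\alpha_i<p$ put
$$\tau\big(\sigma(f)z^\alpha dz_I\big)=\begin{cases}p^{-\#I}f\,dz_I,& z^\alpha=\prod_{i\in I}z_i^{p-1},\\0,&\text{otherwise.}\end{cases}$$
Then $\tau$ commutes with $d$, and $\tau(\sigma(\eta)\wedge\eta')=\eta\wedge\tau(\eta')$ for all forms $\eta,\eta'$. Hence the composite
$$\psi:\ \CC[1/p]\xrightarrow{\ \Phi^{-1}\ }M\otimes_{S,\sigma}\Omega^\bullet[1/p]\xrightarrow{\ 1\otimes\tau\ }\CC[1/p]$$
is a map of complexes with $\psi\phi=1$ and $\psi(\sigma(f)\eta)=f\psi(\eta)$. By (R1) it induces $\phi^{-1}$ on $H^k$.

From \eqref{Verschiebung} we get $\Phi^{-1}(M)\subset\sigma^*\sum_{i\geq0}p^{-i}F^iM$. Since $\tau\Omega^k\subset p^{-k}\Omega^k$, it follows that
\begin{equation}\label{psi bound}
\psi(\CC^k)\subset\sum_{m\geq k}p^{-m}F^m\CC^k\;.
\end{equation}
So $\psi$ is large only in the deep part of the filtration. We now remove that part.

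\subsection{A homotopy}

\begin{lem}\label{homotopy}
Let $0\leq k<g-c$ and $m_0=\lfloor k+\frac12(j+\omega_k)\rfloor$. There is a $K$-linear differential operator $\pi$ on $\CC[1/p]$, which is a map of complexes homotopic to the identity, such that
$$\pi(F^{m_0+1}\CC^k)=0,\qquad\pi(\CC^k)\subset\frac1{a!}\,\CC^k\;.$$
\end{lem}

\begin{proof}
Take a basis $u_1,\dots,u_g$ of $F^1H$ and complete it to a basis of $H$ by $v_1,\dots,v_g$. Let $M'\subset M[1/p]$ be the $S$-span of
$$\frac{u^\alpha}{\alpha_1!\cdots\alpha_g!}\,v^{\alpha'}\otimes\textstyle\bigwedge^jH,\qquad|\alpha|+|\alpha'|=a\;.$$
Then $M\subset M'\subset\frac1{a!}M$, and $M'$ is stable under $\nabla$ by the Leibniz rule. Let $\CC'$ be its de Rham complex, filtered as before. The differential $\partial$ of $\gr^m\CC'$ is $S$-linear and is given by the Kodaira--Spencer map. The fibre of $\gr^m\CC'$ at a geometric point of $U$ with tangent space $T$ is thus a direct summand of $\Kos_m(T,G)$, namely the part of total degree $a$ in $\Gamma E\otimes\Sym E^*$.

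Let $m>m_0$. Every maximal ideal of $S$ contains $p$, so by Proposition~\ref{Koszul} the complex $\gr^m\CC'$ is exact in degrees $\leq k$ modulo every maximal ideal. It is therefore split exact in these degrees: the first differential is a split injection, and one passes to its cokernel and repeats. So there is an $S$-linear map $\zeta$ of degree $-1$ on $\gr^m\CC'$ with $\partial\zeta+\zeta\partial=1$ in degree $k$.

Put $\zeta=0$ for $m\leq m_0$, and use the monomial basis to regard $\zeta$ as an endomorphism of $\CC'$. The operator
$$\pi_0=1-\nabla\zeta-\zeta\nabla$$
preserves $\CC'$, and maps $F^m\CC'^k$ into $F^{m+1}\CC'^k$ for every $m>m_0$. The filtration is finite, so a sufficiently high power $\pi$ of $\pi_0$ kills $F^{m_0+1}\CC'^k$. Finally $\pi(\CC^k)\subset\CC'^k\subset\frac1{a!}\CC^k$.
\end{proof}

\subsection{An estimate for the slopes}

\begin{prop}\label{slope}
If $k<g-c$ then every eigenvalue $\beta$ of $\phi^l$ on $H^k$ satisfies
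$$v_q(\beta)\leq k+\frac{j+\omega_k}2+\frac a{p-1}\;.$$
\end{prop}

\begin{proof}
Put $\Psi=(\pi\psi)^l$. It is $K$-linear and induces $\phi^{-l}$ on $H^k$. Choose a basis $\eta_1,\dots,\eta_r$ of $\CC^k$ over $R$. This identifies $\CC^k[1/p]$ with $\bigcup_{\varrho>1}R_\varrho^r$, and $\CC^k$ with the unit ball for the supremum norm on coefficients. By \eqref{psi bound} and Lemma~\ref{homotopy},
$$\pi\psi(\CC^k)\subset\frac{p^{-m_0}}{a!}\,\CC^k\;.$$
The exponent of $p$ in $a!$ is at most $a/(p-1)$. So $\Psi$ has norm at most $q^{m_0+a/(p-1)}$ for the supremum norm.

Suppose that $v_q(\beta)>m_0+a/(p-1)$, and extend scalars to $K(\beta)$. Then $\beta\Psi$ has norm less than one, so $1-\beta\Psi$ is injective on $\CC^k[1/p]$. We show that it is surjective on cocycles.

An element of $R_\varrho^r$ can be written $\sum\sigma(f_{\alpha,i})z^\alpha\eta_i$ with $0\leq\alpha_1,\dots,\alpha_s<p$, where the $f_{\alpha,i}\in R_{\varrho^p}$ depend continuously on it. Its image under $\psi$ is $\sum f_{\alpha,i}\psi(z^\alpha\eta_i)$. Hence for $\varrho$ close to $1$, $\psi$ maps $R_\varrho^r$ continuously into $R_{\varrho^p}^r$, which embeds compactly in $R_\varrho^r$. The operators $\pi$ and $\nabla$ are matrices of differential operators with coefficients in $R[1/p]$, so they are continuous on $R_\varrho^r$ for $\varrho$ close to $1$.

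Thus the cocycles in $R_\varrho^r$ form a closed subspace on which $\Psi$ is a compact operator. By the Fredholm alternative \cite{Serre}, the injective operator $1-\beta\Psi$ is surjective on this subspace. Letting $\varrho\to1$ we see that $1-\beta\phi^{-l}$ is surjective on $H^k$. By (R1) it is then injective, so $\beta$ is not an eigenvalue.
\end{proof}

\section{Proof of Theorem~\ref{main}}

Put $\vartheta=\frac{p-3}{p-1}\geq\frac12$. We prove the following estimate for the individual terms of \eqref{Newton}. For $j=0$ it concerns the M\"obius sums $h_a$ alone.

\begin{thm}\label{key}
Let $Y$ have complexity at most $D$, and let $s$ be an integer with $\dim Y\leq s\leq2g+1$. Then
$$\Big|\sum_{y\in Y(\fq)}h_a(Q_y)e_j(Q_y)\Big|\leq C^{g+a}q^{s-\kappa(s)/2},$$
where $\kappa(s)=\min\big(s-g-1,\ \max(\kappa_1,\kappa_2)\big)$ and
$$\kappa_1=\vartheta a-\min(j,2g-j),\qquad\kappa_2=\frac{\vartheta a-(2g+2-s)}3\;.$$
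\end{thm}

By \eqref{roots} and Lemma~\ref{count}, it suffices to show that every root of $Y$ has weight at most $2s+w-\kappa(s)$. Note that this quantity increases with $s$.

\subsection{Reduction to standard varieties}
We claim that there are finitely many standard varieties $U_i$, of dimension at most $\dim Y$, with
\begin{equation}\label{strata}
S_\nu(Y)=\sum_iS_\nu(U_i)\qquad\text{for all }\nu\;.
\end{equation}
Give $Y$ its reduced structure. By Noetherian induction it is enough to treat some nonempty open subset $Y_0$, which we may take irreducible. Let $Z$ be the closure of its image in $\bH$. The extension $\fq(Y_0)/\fq(Z)$ is finite. Let $U$ be a model of its maximal separable subextension. After shrinking all three varieties, $Z$ is smooth, $U\to Z$ is \'etale, and $Y_0\to U$ is finite, surjective and purely inseparable. Then $U\to\bH$ is injective on tangent spaces, and $Y_0\to U$ is bijective on points over every finite field. Finally, by Kedlaya \cite{Kedlaya etale}, every smooth irreducible variety over $\fq$ has a dense open subset which is finite and \'etale over an affine space. Shrinking once more makes $U$ standard, and proves \eqref{strata}.

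Every root of $Y$ is a root of some $U_i$. We need no control on the number or the complexity of the $U_i$, since Lemma~\ref{count} is applied to $Y$ itself.

\subsection{Bounding the weights}
Let $U$ be standard of dimension $s$, and put $c=2g+1-s$. Let $\gamma$ be a root of $U$ of weight $2s+w-r$. We must show that $r\geq\kappa(s)$, and so we may assume $r<s-g-1=g-c$.

Put $\beta=q^{s+w}/\gamma$, so that $\beta\bar\beta=q^{w+r}$. Since $\bar\gamma$ is also a root, we may assume that
$$v_q(\beta)\geq\frac{w+r}2=\frac{a+j+r}2\;.$$
By (R2), $\beta$ is an eigenvalue on some $H^k$, and by (R3), $k\leq r$. Proposition~\ref{slope} now gives
$$\frac{a+j+r}2\leq r+\frac{j+\omega_r}2+\frac a{p-1},$$
that is
$$\vartheta a\leq r+\min(j,\ 2g-j,\ 2r+c+1)\;.$$
Hence $r\geq\kappa_1$ and $r\geq\kappa_2$. This proves Theorem~\ref{key}.

\subsection{Conclusion of the proof}
Let $n>2g$, and apply Theorem~\ref{key} with $a=n-j$ to each term of \eqref{Newton}. The quantity $\kappa_1=\vartheta(n-j)-\min(j,2g-j)$ decreases for $j\leq g$ and increases for $j\geq g$. Its least value is
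$$\vartheta(n-g)-g=\vartheta(n-n_p)\;.$$
Summing over $j$ gives the bound of Theorem~\ref{main}. If $n\geq5g$ then $\vartheta(n-n_p)\geq g\geq s-g-1$, which gives its last assertion. \qed

\subsection{The threshold is sharp}\label{sec:sharp}
Let $g=2m-1$ and fix distinct $\alpha_1,\alpha_2,\alpha_3\in\fq$. Let $Y$ be the set of triples $(F,G,\lambda)$, with $F,G$ monic of degrees $m$ and $m-1$, for which
$$Q=G\prod_{i=1}^3(F-\alpha_i\lambda^2G)$$
is square-free. This is a dense open subset of $\A^{g+1}$. It is a family of complexity at most $10$, the fibres being finite by unique factorization. The substitution $X=F/\lambda^2G$, $Z=y/\lambda^3G^2$ maps every curve of the family onto the fixed elliptic curve $Z^2=\prod(X-\alpha_i)$. So a maximal compact subgroup $\mathcal G$ of the geometric monodromy group fixes a plane pointwise.

For given $n$, expand the sequence $q^{\nu n/2}\sum_{Y(\mathbb F_{q^\nu})}\tr\Theta_y^n$ as in \eqref{roots}. By \cite{Deligne}, its roots of the top weight $2(g+1)+n$ have total multiplicity $\int_{\mathcal G}\tr U^n\,dU$. The Ces\`aro means of these integrals converge to the average multiplicity of the eigenvalue $1$ on $\mathcal G$, which is at least $2$. Hence for infinitely many $n$ there is a root of top weight, and the mean of $\tr\Theta^n$ over $Y(\mathbb F_{q^\nu})$ does not tend to zero as $\nu\to\infty$. So no positive $\kappa$ is admissible in Theorem~\ref{main} when $s=g+1$.

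\section{Small powers}

In this section we prove Theorem~\ref{all powers}. Put $d=2g+1$ and $a_0=\lfloor b/12\rfloor$. By \eqref{Newton} it suffices to show that for all $a$ and $j$,
\begin{equation}\label{goal}
\Big|\sum_{Q\in Y(\fq)}h_ae_j-\rho\sum_{Q\in\HH}h_ae_j\Big|\leq C^{g+a}q^{d+1-b/144}\;.
\end{equation}
(The case $a=j=0$ takes care of $n=0$.) Since $e_j=e_{2g-j}$ on $\HH$, we may assume $j\leq g$.

\subsection{The contribution of long M\"obius sums}
Suppose that $a>a_0$, so that $\vartheta a\geq b/24$. Apply Theorem~\ref{key} with $s=d$, both to $Y$ and to $\bH$. We have $\kappa_2\geq\frac b{72}-\frac13$ and $g\geq \frac b{72}$, so each of the two sums is at most $C^{g+a}q^{d+1-b/144}$. This gives \eqref{goal}.

\subsection{A variance estimate}
For $a\leq a_0$ we use the free coefficients, by a calculation like that of Montgomery and Vaughan \cite{MV} for reduced residues in short intervals. Give the set of all monic polynomials of degree $d$ the uniform probability measure, with expectation $\mathbb E$ and norms $\|\cdot\|_1$, $\|\cdot\|_2$. For a function $\varphi$ on this set put
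$$\Pi\varphi(Q)=q^{-b}\sum_{\deg V<b}\varphi(Q+V)-\mathbb E\varphi,$$
where $V$ runs over all polynomials of degree $<b$, monic or not.

\begin{lem}\label{variance}
If $B$ and $m$ are monic of degree at most $a_0$, and $j\leq g$, then
$$\big\|\Pi\big(1_{B^2\mid Q}\,\chi_Q(m)\,e_j(Q)\big)\big\|_2\leq C^gq^{3a_0-b/2}\;.$$
\end{lem}

\begin{proof}
Let $X$ be the set of rational functions $\xi$ of negative degree, including $0$, whose reduced denominator has degree at most $g+3a_0$. Note that $g+3a_0\leq d$. Let $\mathbf e_\xi(Q)$ be the value of $\mathbf e$ at the coefficient of $x^{-1}$ in the expansion of $\xi Q$ at infinity. Let $X_b$ be the set of nonzero $\xi\in X$ with $\deg\xi<-b$. Then $\Pi\mathbf e_\xi=\mathbf e_\xi$ for $\xi\in X_b$, and $\Pi\mathbf e_\xi=0$ for the other $\xi\in X$.

The functions $\mathbf e_\xi$ and $\mathbf e_{\xi'}$ are orthogonal unless $\deg(\xi-\xi')<-d$. Distinct elements of $X$ satisfy $\deg(\xi-\xi')\geq-2g-6a_0$, so each $\mathbf e_\xi$ is orthogonal to all but at most $q^{6a_0}$ of the $\mathbf e_{\xi'}$. Therefore
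\begin{equation}\label{large sieve}
\Big\|\Pi\sum_{\xi\in X}c_\xi\mathbf e_\xi\Big\|_2^2\leq q^{6a_0}\sum_{\xi\in X_b}|c_\xi|^2\;.
\end{equation}

Put $L=B^2m$. For $\deg f=j$, the function $\varphi_f(Q)=1_{B^2\mid Q}\,\chi_Q(mf)$ is periodic modulo $Lf$. Its Fourier expansion is $\sum_\xi\widehat\varphi_f(\xi)\mathbf e_\xi$, over those $\xi\in X$ whose denominator divides $Lf$. By the Chinese Remainder Theorem the coefficients factor over the primes $P\mid Lf$.
\begin{itemize}
\item If $P\nmid B$, the local function is the quadratic or the principal character modulo $P$. Its coefficients at nonzero frequencies are at most $|P|^{-1/2}$. Its coefficient at zero is at most $1$, and vanishes in the quadratic case.
\item If $P^v$ exactly divides $B$, where $v\geq1$, the local function is defined modulo $P^{2v}$ and is supported at $0$. Its coefficients are at most $|P|^{-2v}$.
\end{itemize}
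Hence $|\widehat\varphi_f(\xi)|^2\leq1/|G|$, where $G$ is the reduced denominator of $\xi$. There are at most $2^d$ choices of $G\mid Lf$, and at most $|G|q^{-b}$ elements of $X_b$ with denominator $G$. Thus
\begin{equation}\label{one modulus}
\sum_{\xi\in X_b}|\widehat\varphi_f(\xi)|^2\leq2^dq^{-b}\;.
\end{equation}

Write $f=f_1f_2$, where $f_1$ is the product of the primes $P\nmid L$ which divide $f$ exactly once. If $\widehat\varphi_f(\xi)\neq0$, then $f_1$ is the part of the denominator of $\xi$ which is coprime to $Lf_2$. So for fixed $f_2$ the functions $\widehat\varphi_{f_1f_2}$ have disjoint supports. By \eqref{large sieve} and \eqref{one modulus},
$$\Big\|\Pi\sum_{f_1}\varphi_{f_1f_2}\Big\|_2^2\leq2^dq^{6a_0-b}\,\frac{q^j}{|f_2|}\;.$$
Every $f_2$ has the form $ru^2v^3$ with $r\mid L$ and has degree at most $g$, so $\sum_{f_2}|f_2|^{-1/2}\ll g2^d$. Summing over $f_2$ by the triangle inequality, and dividing by $q^{j/2}$, proves the lemma.
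\end{proof}

\subsection{The contribution of short M\"obius sums}
Let $a\leq a_0$, and consider
$$\varphi(Q)=\mu^2(Q)h_a(Q)e_j(Q)=\sum_{B^2\mid Q}\mu(B)\,h_a(Q)e_j(Q)\;.$$
Write $\varphi=\varphi_1+\varphi_2$, where $\varphi_1$ collects the terms with $\deg B\leq a_0$. There are at most $2q^{a_0}$ such $B$, and at most $q^{a_0}$ terms in the sum \eqref{def eh} defining $h_a$. So Lemma~\ref{variance} gives
$$\|\Pi\varphi_1\|_1\leq\|\Pi\varphi_1\|_2\leq C^gq^{5a_0-b/2}\leq C^gq^{-a_0}\;.$$
For the remaining terms we use \eqref{trivial}:
$$\|\Pi\varphi_2\|_1\leq2\|\varphi_2\|_1\leq2^{4g+a+1}\sum_{\deg B>a_0}|B|^{-2}\leq C^gq^{-a_0}\;.$$

Let $\iota$ be the indicator function of the monic polynomials of degree $d$ which satisfy the equations of $Y$. It has mean $\rho$, and is unchanged by adding a polynomial of degree $<b$. The left side of \eqref{goal} therefore equals
$$q^d\big|\mathbb E(\iota\varphi)-\rho\,\mathbb E\varphi\big|=q^d\big|\mathbb E(\iota\,\Pi\varphi)\big|\leq C^gq^{d-a_0}\leq C^gq^{d+1-b/12}\;.$$
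This proves \eqref{goal}, and with it Theorem~\ref{all powers}. \qed

\end{document}
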